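\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title{Consistent Hashing with Perfectly Balanced Loads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $m$ clients (balls) spread over $n$ servers (bins), where both come and go, and where a ball must be found from its ID without a directory. Mirrokni, Thorup and Zadimoghaddam guarantee a maximum load of $\ceil{(1+\eps)m/n}$ while losing a factor $O(1/\eps^2)$ in the cost of searches and in the number of balls moved. Aamand, Knudsen and Thorup reduced the loss to $O(\log(1/\eps))$ for searches and $O(1/\eps)$ for moves.

We remove the dependence on $\eps$. In our scheme every load is $\floor{m/n}$ or $\ceil{m/n}$. In expectation, a search visits $O(1)$ bins, a ball update moves $O(1)$ balls, and a bin update moves $O(m/n)$ balls. All three bounds are optimal up to constant factors, and for $m\ge n/2$ the bounds on moves hold in the worst case. A bin stores only its balls and two bits, and 5-independent hashing suffices (Theorem~\ref{thm:main}).

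Our search lets the balls it sees decide where it goes next. If it must instead visit the bins in a fixed order, we lose a factor $O(\log\log(1/\eps))$ in moves, which matches a known lower bound (Theorem~\ref{thm:fixed}). For large $c=1+\eps$, we also sharpen the factor $1+O((\log c)/c)$ of Mirrokni et al.\ to $1+O(1/c)$, using 7-independent hashing (Theorem~\ref{thm:large}).
\end{abstract}

\section{Introduction}
A distributed service has to assign its clients, or \emph{balls}, to its servers, or \emph{bins}. The \emph{load} of a bin is its number of balls. An \emph{update} inserts or deletes one ball or one bin, and updates arrive one at a time in any order. We write $m$ and $n$ for the current numbers of balls and bins. We want three things: no bin should be overloaded, an update should move few balls, and a ball should be easy to find.

The last requirement is what makes this a hashing problem. A search knows the ID of a ball, the hash functions, and the current set of bins. It knows nothing about the other balls or about past updates. It learns the contents of a bin by \emph{visiting} it, and we count its visits. Bins hold no pointers to balls stored elsewhere.

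Each goal has an obvious limit. Some bin has load at least $\ceil{m/n}$. A search makes at least one visit. A ball update moves at least that ball, and deleting a bin moves $m/n$ balls on average. Previous schemes trade the first goal against the others. We show that the first limit can be met exactly while the others are met within constant factors.

\subsection{Background: Consistent hashing with bounded loads}\label{sec:background}
Consistent hashing \cite{KLL97} maps balls and bins to a circle of length one. A ball \emph{hashes to} the first bin after it in clockwise order. Storing it there gives few moves but uneven loads.

\paragraph{Forwarding.}
Mirrokni, Thorup and Zadimoghaddam \cite{MTZ18} fix a parameter $c=1+\eps$ and give the bins capacities of at most $\ceil{cm/n}$. The capacities are positive, differ by at most one, and sum to $\max\{n,\ceil{cm}\}$. A ball may \emph{pass} the bin it hashes to and some of the following bins, but it never passes a non-full bin. To maintain this rule, an overfull bin forwards a ball to the next bin, and a hole in a bin is filled by a ball that has passed it. A ball update comes with $O(c)$ unit changes of capacity, and a bin update with $O(\ceil{cm/n})$. These are made one at a time, at bins chosen independently of the hashing, and the total capacity stays at least $cm$. We call this the \emph{forwarding scheme}. Versions of it have been used at Google and Vimeo \cite{MTZ18}.

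With 5-independent hashing, its expected costs are as follows. For $\eps\le1$, a search visits $O(1/\eps^2)$ bins, a ball update moves $O(1/\eps^2)$ balls, and a bin update moves $O(m/(n\eps^2))$ balls. For $c\ge2$, the costs are within a factor $1+O((\log c)/c)$ of those of plain consistent hashing.

\paragraph{Later work.}
Chen, Coleman and Shrivastava \cite{CCS21} proposed forwarding by random jumps. The best previous bounds that we know for a changing set of bins are due to Aamand, Knudsen and Thorup \cite{AKT21}. With capacity $C=(1+\eps)m/n$ and $1/\eps=m^{o(1)}$, they get $O(\log(1/\eps))$ visits per search, $O(1/\eps)$ moves per ball update, and $O(C/\eps)$ moves per bin update. Their bounds improve as $C$ grows, but the loss in moves becomes constant only at $C=\Omega(1/\eps^2)$.

\subsection{Our algorithmic solution: Using balls as pointers}\label{sec:algorithm}
Most balls can be stored close to where they hash. The rest must go far away, and a search must be told where. A ball stored away from its hash location can be read as a pointer to that location, so we rearrange some of the easy balls into linked lists that lead to the hard ones. Reading keys as pointers is the central idea of the partner hashing of Bender, Kuszmaul and Zhou \cite{BKZ25}, which we discuss in Section~\ref{sec:alternatives}.

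\paragraph{Modes.}
We draw $\theta\in[1/4,1/2]$ uniformly, once and for all. If $m<\theta n$, the system is \emph{sparse}, and we run the forwarding scheme with $c=2$, in which all capacities are then one. Otherwise it is \emph{dense}, and the rest of this subsection applies. Every bin keeps one bit for the mode and one \emph{alarm} bit. The latter is defined below and is also the same in all bins.

\paragraph{Slots.}
A bin keeps its balls in an array, and $(b,j)$ denotes entry $j\ge0$ of bin $b$. We order all such pairs by $j$ and then by the ID of $b$. The first $m$ pairs are the \emph{slots}, and each slot will hold exactly one ball. Thus every load is $\floor{m/n}$ or $C=\ceil{m/n}$. Since $m\ge n/4$, we have $C\le5m/n$.

Let $h$ and $g$ be independent 5-independent hash functions into the circle $[0,1)$.\footnote{We use real hash values so that there are no ties. For Theorem~\ref{thm:main}, values of $w\ge3\log_2(m+n)$ bits suffice, with ties broken by ID. Appending random bits changes the circular order with probability $O((m+n)^22^{-w})$, and a dense search never makes more than $2n+1$ visits.} Ball $x$ has position $h(x)$. The pair $(b,j)$ has position $g(b)+\phi(j)\bmod1$, where $\phi(0),\phi(1),\ldots$ is the bit-reversal sequence $0,\frac12,\frac14,\frac34,\ldots$. Slots thus act as the virtual bins of \cite{KLL97}. If $D$ is a power of two, the pairs $(b,j)$ with $j<D$ are equally spaced around the circle.

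\paragraph{Blocks and short pairs.}
Listing balls and slots by position gives a cyclic word with $2m$ \emph{letters}. A \emph{block} is a maximal run of balls together with the maximal run of slots after it. Its first slot is its \emph{anchor}, and its last ball is the \emph{owner} of that anchor. The \emph{home} of a ball is the first slot after it, which is the anchor of its block.

Let $K$ be a large constant, fixed in Section~\ref{sec:global}. Read balls as opening brackets and slots as closing brackets. A ball and a slot form a \emph{short pair} if their brackets match and the stretch from the ball to the slot has at most $2K$ letters. In particular, an anchor and its owner form a short pair. A letter in no short pair is \emph{loose}, and a block without loose letters is \emph{quiet}. There are equally many loose balls and loose slots, say $L$ of each. Only the first $K$ slots and the last $K$ balls of a block can be in short pairs, so
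\begin{equation}\label{eq:block}
\text{a block with $d$ loose letters has at most $K+d$ slots and at most $K+d$ balls.}
\end{equation}

\paragraph{Relays.}
Each slot gets a fair coin flip when it is created. Searches never need these coins. A \emph{relay} consists of six consecutive quiet blocks whose anchors have coins $1,0,0,0,0,0$. Two such patterns cannot overlap, so relays are disjoint. Let $P$ be their number. The alarm bit is set if and only if $P<L$.

\paragraph{Placing the balls.}
We keep three lists in independent uniformly random orders: the loose balls $x_1,\ldots,x_L$, the loose slots $t_1,\ldots,t_L$, and the relays $G_1,\ldots,G_P$. Start with the ball of each short pair in the slot of that pair, and then do the following.
\begin{enumerate}
\item For $P<i\le L$, put $x_i$ in $t_i$.
\item For $i\le\min\{L,P\}$, let $G_i$ have anchors $a_1,\ldots,a_6$ with owners $y_1,\ldots,y_6$. Put
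\[x_i\text{ in }a_3,\qquad y_3\text{ in }a_4,\qquad y_4\text{ in }t_i.\]
We call $a_2$ the \emph{link} of $x_i$, and $a_5$ the link of $t_i$.
\item The \emph{loop} of a non-quiet block is the cyclic sequence consisting of its anchor followed by the links of its letters, in the order of those letters. Put in each slot of a loop the owner of the next slot of that loop.
\end{enumerate}
Loops are disjoint and avoid the slots filled in steps 1 and 2, so every slot gets one ball. Let $f(s)$ be the home of the ball stored in $s$. Each loop is a cycle of $f$. We call $s$ \emph{fixed} if $f(s)=s$. Only anchors can be fixed, and the first and last anchors of a relay always are.

\paragraph{Scanning the circle.}
A search for $x$ first visits the bin that $x$ hashes to in plain consistent hashing. There it learns the two bits and a load $\ell\in\{C-1,C\}$. Let $D$ be the least power of two above $\ell$. Every slot is among the \emph{candidates} $(b,j)$ with $j<D$, and a visit to $b$ shows whether $(b,j)$ is a slot and which ball it holds. The search can therefore scan the slots clockwise from any point, at one visit per candidate. The next candidate after a point $p$ is given by the successor of $Dp\bmod1$ among the numbers $Dg(b)\bmod1$, so the routing table has only $n$ entries. A scan from the position of the ball in $s$ finds $f(s)$. A scan that arrives at a slot from the previous slot can tell whether it is fixed.

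\paragraph{Searching.}
The \emph{view} $V(s,j)$ consists of the $j$ slots after $s$, cut off after the first fixed one. A \emph{walk} from a slot $s_0$ does the following for $i=0,1,\ldots$.
\begin{enumerate}
\item Compute $s_{i+1}=f(s_i)$ and read $V(s_{i+1},K)$.
\item If $s_{i+1}=s_0$, read $V(s_j,K+i)$ for $j=0,\ldots,i$, and stop.
\item If $s_{i+1}\in\{s_1,\ldots,s_i\}$ or $s_i\in V(s_{i+1},K)$, stop.
\end{enumerate}
The search walks from each of the first $K+1$ slots after $h(x)$, and reports $x$ absent if it never sees it. If the alarm is set, or once the scans and walks have used $n$ visits, it visits all the bins instead.

The role of $y_3$ is to end a walk from the loose slot $t_i$ inside the relay, by step 3. Otherwise the walk would go on to the loop of the block of $x_i$, which may be long.

\paragraph{Updates.}
After an update we adjust the three lists and move the balls whose prescribed slots have changed. To add an element to a list, we append it and swap it with a uniformly random entry, possibly itself. To remove an element, we move the last entry into its place. Both operations keep the order uniformly random and alter at most two entries. On entering the dense mode we draw fresh coins and orders. The coins and lists belong to the allocator, which may simulate the system globally as in \cite{MTZ18}.

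\subsection{Our results}
Expectations refer to a sequence of updates and searches that is chosen independently of the random choices of the scheme.

\begin{theorem}\label{thm:main}
With 5-independent hashing, the scheme above has the following properties for all $m$ and $n$.
\begin{itemize}
\item[(a)] Every load is $\floor{m/n}$ or $\ceil{m/n}$.
\item[(b)] A search for any given ball, present or absent, visits $O(1)$ bins in expectation.
\item[(c)] In expectation, a ball update moves $O(1)$ balls and a bin update moves $O(m/n)$ balls. If $m\ge n/2$ before and after the update, these bounds hold for every outcome of the random choices.
\end{itemize}
\end{theorem}

By (a), one scheme respects the bound $\ceil{(1+\eps)m/n}$ for all $\eps\ge0$ at once. For large $c$ the constant factors are of interest too, and there we sharpen the analysis of forwarding.

\begin{theorem}\label{thm:large}
Run the forwarding scheme with $c\ge2$ and 7-independent hashing. In expectation, a search visits $1+O(1/c)$ bins, a ball update moves $O(1/c)$ other balls, and a bin update moves $O(m/(cn))$ balls apart from those that hash to the bin.
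\end{theorem}

Together the two theorems give a factor $1+O(1/c)$ for every $c\ge1$.

In \cite{MTZ18,AKT21}, the contents of the bins affect only when a search stops, and not where it goes. Our last result shows what can be done under this restriction.

\begin{theorem}\label{thm:fixed}
For $0<\eps\le1/4$ and fully random hashing, there is a scheme with maximum load $\ceil{(1+\eps)m/n}$ in which the order of the visits of a search depends only on the ball, the hash functions, the set of bins, and a power of two $M\in[m,4m)$. In expectation, a search for a present ball visits $O(1)$ bins, a ball update moves $O(\log\log(1/\eps))$ balls, and a bin update moves $O((m/n)\log\log(1/\eps))$ balls. With one stop bit per array entry, the search bound also holds for absent balls.
\end{theorem}

The bound for ball updates is optimal at unit capacities. Indeed, fixing the bins and keeping $m$ near $n/(1+\eps)$ gives a hash table with fixed probe sequences and load factor $1-\Theta(\eps)$. By \cite{BKZ24}, such a table with $O(1)$ expected successful search time must move $\Omega(\log\log(1/\eps))$ keys per update, in amortized expectation.

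\paragraph{History independence.}
The schemes of \cite{MTZ18,AKT21} can be made \emph{strongly} history independent: the current sets and the hash functions determine the state. This is incompatible with Theorem~\ref{thm:main}, since Kuszmaul \cite{Kus23} proved that it forces $\widetilde\Omega(\log(1/\eps))$ expected moves at unit capacities. Our dense scheme is \emph{weakly} history independent in the sense of Naor and Teague \cite{NT01}: the current sets determine the distribution of its state.

\paragraph{Scope.}
We count visits and moves, and not the computation of the allocator. Our constants are very large, and we do not propose the schemes for practical use as they stand. Unlike \cite{MTZ18}, we do not analyze simple tabulation.

\subsection{Full hash tables as an alternative?}\label{sec:alternatives}
The closest techniques come from hash tables without metadata, a subject going back to \cite{FNSS88}. Partner hashing \cite{BKZ25} runs at load factor one with constant-time operations, with high probability. It swaps pairs of keys to encode a random-access memory. Rainbow hashing \cite{BKZ24} uses fixed probe sequences, with constant-time searches and $O(\log\log(1/\eps))$-time updates. We take the use of keys as pointers from the former, and the hierarchy of sizes in Section~\ref{sec:fixed} from the latter.

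Both tables live in an array that grows and shrinks at its end. To run them on a changing set of bins, one would have to number the bins. A numbering that depends on past updates is not available to our searches. A numbering determined by the current set is strongly history independent, so by \cite{Kus23} it cannot be maintained with $O(1)$ expected changes per update. Our schemes use only the circular order.

Multiple choices are another option. Bender, Kuszmaul, Shi and Silver \cite{BKSS26} obtain load $m/n+O(1)$ with high probability, using two choices and $O(\log\log(m/n))$ expected moves. Their set of bins is fixed.

\section{High Level Analysis}
This section proves Theorem~\ref{thm:main}, assuming one probabilistic statement, Theorem~\ref{thm:typical}. Until Section~\ref{sec:light} the system is dense.

\subsection{Correctness of searches}
\begin{lemma}\label{lem:correct}
A search finds every ball that is present.
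\end{lemma}
\begin{proof}
We may assume that the search does not visit all bins. Then $L\le P$, so every loose letter has a link.

We claim that a walk from a slot on a loop goes all the way around and ends in step 2. Let $s$ and $s'=f(s)$ be consecutive on the loop. It suffices to find a fixed slot between $s'$ and $s$, going clockwise from $s'$. At least one of the two is a link. If they are not in the same relay, the path from $s'$ to $s$ leaves or enters a relay, and so meets its last or first anchor. If they are in the same relay, then $s=a_2$ and $s'=a_5$, because a loop lists the links of balls before those of slots. Then $a_6$ lies between them. This proves the claim.

Now consider the ways in which a ball $x$ can be stored. If it is in the slot of its short pair, it is in one of the first $K$ slots after $h(x)$. If it owns a slot on a loop, that slot is its home, and the walk from there reads the whole loop. If $x=x_i$, its home is on a loop through the anchor $a_2$ of $G_i$, and $a_3\in V(a_2,K)$ by \eqref{eq:block}. If $x=y_3$, then $a_4$ is among the first $K+1$ slots after $h(x)$, again by \eqref{eq:block}.

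Finally, if $x=y_4$, then $a_5$ is among those slots. The walk from $a_5$ traverses the loop of the block containing $t_i$. If this block has anchor $a$ and $d$ loose letters, the walk reads $V(a,K+d)$. By \eqref{eq:block}, this view contains $t_i$.
\end{proof}

\subsection{Bounding the number of moves}
\begin{lemma}\label{lem:moves}
Between dense configurations, a ball update always moves $O(1)$ balls and a bin update always moves $O(m/n)$ balls.
\end{lemma}
\begin{proof}
A ball update inserts or deletes one ball and one slot. Inserting a bin creates its $O(m/n)$ slots and deletes equally many from the end of the order of pairs. Deleting a bin does the reverse. We view the update as a sequence of single-letter edits of the word, insertions first. Short pairs, blocks, relays and loops make sense for the intermediate words too, if we assign links for the indices $i$ present in all three lists. The ball prescribed for a slot is determined by its short pair, by the list entries with one index $i$, or by the owner of its successor on a loop. It suffices to show that one edit changes this information for $O(K)$ slots.

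The partner of a letter in a short pair is determined by the $2K$ letters on each side of it. A relay has at most $12K$ letters. Hence an edit changes $O(K)$ short pairs, and $O(K)$ elements enter or leave the lists. Here a relay whose anchors or owners change counts as leaving and entering. So the list entries change at $O(K)$ indices. Only $O(1)$ blocks split, merge, or change their anchor or owner.

For the loops, form one cyclic sequence that lists, for each non-quiet block in order, its anchor and then its links. The loops are obtained by cutting this sequence before each of these anchors and closing up the pieces. By the previous paragraph, the edit changes the sequence by $O(K)$ insertions and deletions. Each of them changes $O(1)$ successors on loops, even when it splits or merges pieces.
\end{proof}

\subsection{Typical configurations}
Let $D^*$ be the least power of two above $C$. The positions of the pairs $(b,j)$ with $j<D^*$ are the \emph{grid points}. They include the candidates of every search, and there are at most $2Cn\le10m$ of them. The \emph{price} of an arc is its number of grid points, counted with multiplicity if the arc wraps around. It bounds the cost of scanning the arc. We use three kinds of prices.
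\begin{itemize}
\item For a relay $G$, let $\pi(G)$ be the price of the arc from its first letter to its last. Relays are disjoint, so $\sum_G\pi(G)\le10m$.
\item For a block $B$ with $d_B$ loose letters, let $\pi(B)$ be the price of the arc from its first letter to the $(K+d_B)$th slot after its anchor. Thus $\pi(B)\ge d_B$.
\item For a ball $x$, present or absent, let $\pi(x)$ be the price of the arc from the $8K$th slot before $h(x)$ to the $8K$th slot after it.
\end{itemize}
Let $Z$ consist of the $K$ slots before $h(x)$ and the $K+1$ slots after it. A relay has at most $6K$ slots, so $\pi(G)\le\pi(x)$ if $G$ meets $Z$. Let $\pi^*(x)$ be $\pi(x)$ plus the prices of the blocks with anchor in $Z$. We write $B_e$ for the block containing the letter $e$.

\begin{theorem}\label{thm:typical}
Consider a dense configuration in which $n$ exceeds a sufficiently large constant.
\begin{itemize}
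\item[(a)] With probability $1-O(1/n)$, we have $L\le m/6000\le P$.
\item[(b)] For any given ball $x$, present or absent, $\E[\min\{n,\pi^*(x)\}]=O(1)$. For any given letter $e$, $\E[\min\{n,\pi(B_e)\}]=O(1)$.
\end{itemize}
\end{theorem}

\subsection{Bounding the expected number of visits}
Let $Q$ be the number of visits that the scans and walks for $x$ would make if they were not cut off. Without an alarm, the search makes at most $1+2\min\{n,Q\}$ visits, and it never makes more than $2n+1$. We may therefore assume that $n$ is large, and the failure of Theorem~\ref{thm:typical}(a) contributes $O(1)$ to the expectation. Fix hash values and coins with $L\le m/6000\le P$. Only the orders of the three lists remain random.

For a loose letter $e$, let $G(e)$ be the relay containing its link. For a block $B$, put
\[T(B)=\pi(B)+\sum_{\text{loose }e\in B}\pi(G(e)).\]
Going around the loop of $B$ and reading its views costs $O(T(B))$, because the view from a link ends inside its relay. We classify the walks of the search by their first slot.
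\begin{itemize}
\item From a loose slot $t$, the walk goes to the anchors $a_4$ and $a_3$ of $G(t)$. It stops there since $a_4\in V(a_3,K)$. The cost is $O(\pi(G(t)))$.
\item From a slot in a short pair that is not an anchor, one step of cost $O(\pi(x))$ leads to an anchor in $Z$. If the walk continues, it does so as in one of the next two cases.
\item From an anchor in $Z$ that is fixed, or is $a_4$ of a relay in use, the walk stops after one step. The cost is $O(\pi(x))$.
\item Any other anchor in $Z$ is on the loop of a block $B$, or is $a_3$ of $G(e)$ for a loose ball $e\in B$. The walk goes at most once around that loop, at cost $O(T(B))$. Either the anchor of $B$ is in $Z$, or $G(e)$ meets $Z$ for some loose $e\in B$.
\end{itemize}
There are $K+1=O(1)$ walks. Writing $[\cdot]$ for an indicator, we get
\begin{equation}\label{eq:cost}
Q=O\Bigl(\pi(x)+\sum_{\text{loose }t\in Z}\pi(G(t))+\sum_{B\text{ with anchor in }Z}T(B)
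+\sum_{G\text{ meeting }Z}\ \sum_{\text{loose }e}[G(e)=G]\,T(B_e)\Bigr).
\end{equation}
The sums over $t$, $B$ and $G$ have at most $2K+1$ terms each.

Each $G(e)$ is uniform among the $P$ relays, so $\E[\pi(G(e))]\le10m/P=O(1)$ and $\E[T(B)]=O(\pi(B))$. Now condition on the first two lists and on $G(e)=G$, where $G$ meets $Z$. Exactly two letters use $G$, and the relay of every other loose letter is uniform among the remaining $P-1$. Hence
\[\E[T(B_e)\mid G(e)=G]\le2\pi(G)+O(\pi(B_e))=O(\pi(x)+\pi(B_e)).\]
The function $\min\{n,\cdot\}$ is concave and subadditive, and $\Pr[G(e)=G]=1/P=O(1/m)$. So \eqref{eq:cost} gives
\[\E[\min\{n,Q\}]=O\Bigl(\min\{n,\pi^*(x)\}+\frac1m\sum_e\min\{n,\pi(B_e)\}\Bigr),\]
where the sum may be extended to all $2m$ letters. By Theorem~\ref{thm:typical}(b), the expectation of the right side over the hash values is $O(1)$.

\subsection{Light loads}\label{sec:light}
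In the sparse mode, every load is $0$ or $1$. The bounds of \cite{MTZ18} for $c=2$ give $O(1)$ visits, $O(1)$ moves per ball update, and $O(m/n)$ moves per bin update, all in expectation.

It remains to pay for changes of mode, where we may move every ball. As in \cite{HHM05}, the random threshold makes these rare. An update between $m$ and $m+1$ balls can change the mode only if $m<n/2$, and does so with probability at most $4/n$. An update between $n$ and $n+1$ bins can change it only if $m<(n+1)/2$, and does so with probability at most $4m/(n(n+1))$. The expected costs are $O(1)$ and $O(m/n)$. When $m\ge n/2$ the system is always dense, so Lemma~\ref{lem:moves} applies. This proves Theorem~\ref{thm:main}.

We note that an update changes the mode or the alarm with probability $O(1/n)$. Keeping the two bits current thus takes $O(1)$ expected writes per update.

\section{Analyzing typical configurations}
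We now prove Theorem~\ref{thm:typical}. Throughout, $n$ is large, and hence so is $m\ge n/4$.

\subsection{Basic probability bounds}
We use the standard moment bound. If $X$ is a sum of $2k$-independent variables with values in $[0,O(1)]$, where $k$ is a constant, and $\mu=\E[X]$, then
\begin{equation}\label{eq:moment}
\Pr[|X-\mu|\ge y]=O\bigl((\mu+\mu^k)/y^{2k}\bigr).
\end{equation}

\begin{lemma}\label{lem:cells}
Cut the circle into $q\ge2C$ equal cells, and put $\lambda=m/q$. Let cell $i$ contain $X_i$ balls and $Y_i$ slots. With probability at least $1-4C/q$, both $\sum_i(X_i-\lambda)^2$ and $\sum_i(Y_i-\lambda)^2$ are at most $2m$.
\end{lemma}
\begin{proof}
The $C_b\le C$ slots of a bin $b$ are more than $1/(2C)$ apart, so they lie in distinct cells. Let $v_b\in\{0,1\}^q$ indicate these cells, and let $\xi_b=v_b-\E[v_b]$. Every coordinate of $\E[v_b]$ equals $C_b/q$, so $\|\xi_b\|^2\le C_b$ always. Thus
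\[\sum_i(Y_i-\lambda)^2=\Bigl\|\sum_b\xi_b\Bigr\|^2\le m+2\sum_{b<b'}\langle\xi_b,\xi_{b'}\rangle.\]
The terms of the last sum have mean zero. They are uncorrelated by 4-independence, since among two different pairs some bin occurs only once. Also $\langle\xi_b,\xi_{b'}\rangle=\langle v_b,v_{b'}\rangle-C_bC_{b'}/q$, so its variance is at most $C\,\E[\langle v_b,v_{b'}\rangle]=C\,C_bC_{b'}/q$. By Chebyshev's inequality, the right side exceeds $2m$ with probability at most $2C/q$. The same argument applies to balls, each treated as a bin with one slot.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:typical}(a)}\label{sec:global}
We apply Lemma~\ref{lem:cells} twice, both times with $q=\Theta(m)$. As $C\le5m/n$, its hypothesis holds and its failure probability is $O(1/n)$.

\paragraph{Many blocks.}
Take $q=\floor{m/8}\ge m/10$. At most $2m/\lambda^2\le q/4$ cells have no ball, and at most $q/4$ have no slot. Each of the other cells contains two adjacent letters of different kinds. There are two such adjacencies per block, so the number of blocks is at least $q/4\ge m/40$.

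\paragraph{Few loose letters.}
Put $z=360000$ and $K=2z^3$. Take $q=z\ceil{m/z^3}$, so that $\lambda\le z^2$ and $q\le2m/z^2$. By Cauchy--Schwarz,
\[\Delta:=\sum_i\bigl(|X_i-\lambda|+|Y_i-\lambda|\bigr)\le2\sqrt{2mq}\le4m/z.\]
Split the cells into $q/z$ groups of $z$ consecutive cells. Let $\Delta_\Gamma$ be the contribution of a group $\Gamma$ to $\Delta$. We claim that $\Gamma$ has at most $\lambda+2\Delta_\Gamma$ loose balls.

If $\Gamma$ has more than $K\ge2z\lambda$ balls, their number is at most $2\Delta_\Gamma$. Otherwise every ball whose bracket closes inside $\Gamma$ is in a short pair. The number of other balls is the largest excess of balls over slots in a final segment of $\Gamma$. If this segment starts in cell $j$, the excess is at most $X_j+\sum_{i>j}(X_i-Y_i)\le\lambda+\Delta_\Gamma$, where the sum is over cells of $\Gamma$. This proves the claim, and so
\[L\le q\lambda/z+2\Delta\le9m/z=m/40000.\]

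\paragraph{Many relays.}
At most $2L$ blocks are not quiet. Hence at least $m/40-12L\ge m/41$ windows of six consecutive blocks are entirely quiet. Over the coins, each is a relay with probability $1/64$. Any two of these events are independent or mutually exclusive, so the variance of $P$ is at most its mean, which is at least $m/2624$. By Chebyshev's inequality, $P\ge m/6000$ with probability $1-O(1/m)$. \qed

\subsection{Proof of Theorem~\ref{thm:typical}(b)}
Let $p$ be the position of the given ball or letter, and unroll the circle periodically onto the line. For a power of two $r\in[K,n]$, consider the 50 consecutive intervals of length $r/m$ on each side of $p$. Call $r$ \emph{regular} if each of these intervals contains between $r/2$ and $2r$ balls, between $r/2$ and $2r$ slots, and at most $20r$ grid points. Let $R$ be the least regular $r$, or $n$ if there is none.

Suppose $r$ is regular. Every interval has letters of both kinds, so a run of letters of one kind meets at most two intervals. Thus a block near $p$ meets at most four intervals and has $d_B\le16r$. The next $K+d_B\le17r$ slots after its anchor lie within 35 further intervals. The set $Z$ lies within four intervals on each side of $p$, and the arc defining $\pi(x)$ lies within 16 on each side. All the arcs in the theorem are therefore covered by the 100 intervals, and each has price $O(r)$. Both minima in the theorem are thus $O(R)$.

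Condition on the one hash value that determines $p$. The other balls remain 4-independent, and so do the other bins. An interval has length at most $n/m\le4$. A ball contributes at most 4 to its count of balls, and a bin contributes at most $D^*n/m+1\le11$ to its counts of slots and grid points. Up to $O(1)$, the three means are $r$, $r$, and at most $10r$. By \eqref{eq:moment} with $k=2$, the probability that $r$ is not regular is $O(1/r^2)$. Summing over powers of two,
\[\E[R]\le2K+\sum_r2r\cdot O(1/r^2)=O(1).\]
This completes the proof of Theorem~\ref{thm:typical}. \qed

\section{Large balancing parameters}
Here we prove Theorem~\ref{thm:large}. For bounded $c$ it follows from \cite{MTZ18}, so let $c$ be large. We may also assume $n\ge2$, since a single bin never forwards.

Consider a settled configuration of the forwarding scheme with all capacities at least $\kappa\ge1$, and suppose that $\gamma=\kappa n/m$ is large. Let $p$ be the position of a given absent ball or of a given bin, present or absent. Let $J_t$ be the arc from the $2t$th bin before $p$ to the $2t$th bin after $p$, not counting a bin at $p$. If there are too few bins, $J_t$ is the whole circle. For $a\in\{1,2\}$, let $W_a$ be the sum of the powers of two $t$ for which $J_t$ contains at least $\max\{a,t\kappa\}$ balls.

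\begin{lemma}\label{lem:W}
With 7-independent hashing, $\E[W_a]=O(\gamma^{-a})$.
\end{lemma}
\begin{proof}
Fix $p$, which leaves 6-independence. If $n|J_t|\ge ut$ with $u\ge16$, one of the two arcs of length $ut/(2n)$ next to $p$ has fewer than $2t$ bins, while its mean is at least $ut/4$. By \eqref{eq:moment} with $k=3$, this has probability $O((ut)^{-3})$. For $\nu=m|J_t|$ we get
\[\E[\nu^a]=O((t\kappa/\gamma)^a),\qquad\Pr[\nu>t\kappa/4]=O((\gamma t)^{-3}).\]
Now fix bin positions with $\nu\le t\kappa/4$, and let $X$ count the balls in $J_t$. Let $X^{\underline a}$ be $X$ if $a=1$ and $X(X-1)$ if $a=2$. The polynomial $X^{\underline a}(X-\nu)^4$ is nonnegative at nonnegative integers and has degree at most six. Its expectation is thus the same as for a binomial variable. Summing over the ordered $a$-tuples of balls, this is at most $\nu^a\,\E[(X'+a-\nu)^4]=O(\nu^a(1+\nu^2))$, where $X'$ is binomial with parameters $m-a$ and $|J_t|$. Markov's inequality gives
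\[\Pr[X\ge\max\{a,t\kappa\}]=O\bigl(\nu^a(1+\nu^2)/(t\kappa)^{a+4}\bigr)=O\bigl(\nu^a/(t\kappa)^{a+2}\bigr).\]
Averaging over the bins, $t$ contributes to $W_a$ with probability $O(\gamma^{-a}t^{-2})$. Multiply by $t$ and sum.
\end{proof}

Consider a maximal run of $d$ full bins that includes a bin at or next to $p$, and choose a power of two $t$ with $t\le d<2t$. The bin before the run is not full, so all balls that are in the run or pass one of its bins hash to the run. They lie in $J_t$. Therefore $d\le2W_1$, and $d\le2W_2$ if some ball passes a bin of the run.

During an update with $m\ge1$, all capacities lie between $\kappa$ and $O(\kappa)$ for some $\kappa=\Theta(\max\{1,cm/n\})$. So $\gamma=\Omega(c)$. We go through the operations.

\paragraph{Searching, inserting or deleting a ball.}
Use the configuration without the ball. The numbers of extra visits and of other balls moved are at most the length of the run containing the bin it hashes to. This is at most $2W_1$, which has expectation $O(1/c)$.

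\paragraph{Changing a capacity by one.}
Use the configuration with the smaller capacity. If anything moves, some ball passes the bin in this configuration, and there is at most one move per bin of its run. The expected number of moves is $O(\gamma^{-2})$. The changes thus cost $O(c/\gamma^2)=O(1/c)$ for a ball update, and $O(\kappa/\gamma^2)=O(m/(cn))$ for a bin update.

\paragraph{Opening or closing a bin.}
Use the configuration without the bin $b$. If no ball passes either of the two bins next to its position, only balls hashing to $b$ move. Otherwise take the run containing a passed neighbor. In this configuration, every ball that moves lies in that run or in the bin after it. There are $O(\kappa W_2)$ such balls, with expectation $O(m/(cn))$. This proves Theorem~\ref{thm:large}. \qed

\section{Searching in a fixed order}\label{sec:fixed}
We prove Theorem~\ref{thm:fixed}. The balls that cannot be stored locally now displace one another along paths in a fixed network. The network is built on a tree whose node sizes grow doubly exponentially, as in rainbow hashing \cite{BKZ24}. Inside each node we use a nonblocking network of Clos \cite{Clo53}.

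\subsection{The scheme}
Draw $\theta\in[0,1)$ uniformly and put $M=2^{\ceil{\theta+\log_2m}}$. A ball update changes $M$ with probability $O(1/m)$, and then we rebuild, at expected cost $O(1)$. Order the pairs $(b,j)$ by $j$ and then by a random hash of $b$. The first $\ceil{(1+\eps)m}$ pairs are the slots, which gives the load bound. The first $2M$ are the candidates. All balls and pairs now have independent uniform positions. A slot is \emph{active} if the forwarding scheme, with the slots as bins of capacity one, would fill it. There are $m$ active slots, and these are the ones we fill.

\paragraph{The tree.}
Cut the circle into $M$ equal \emph{unit arcs}. Let $w_0$ be a large constant power of two, and let $w_{i+1}$ be the least power of two that is at least $w_i^{1.01}$. At the first level where $w_i\ge M$, we set $w_i=M$ and stop. The \emph{nodes} of level $i$ are the aligned arcs consisting of $w_i$ unit arcs. They form a tree under inclusion.

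A \emph{carrier} is a ball immediately followed by a slot in the same unit arc. Its slot is active. The remaining balls are \emph{sources}, and the remaining active slots are \emph{sinks}. Let $\delta(v)$ be the number of sources minus the number of sinks in node $v$. The edge from $v$ to its parent has $|\delta(v)|$ numbered \emph{strands}, directed upward if $\delta(v)>0$ and downward otherwise. At each internal node we match the incoming strands with the outgoing ones. At a leaf we do the same, counting sources as incoming and sinks as outgoing. This splits the strands into paths from sources to sinks.

\paragraph{The network.}
The edge above a node of level $i$ has $\ceil{w_i^{0.55}}$ \emph{ports}, which belong to that node and are used by the first strands of the edge. The edges incident with an internal node of level $i$ have $O(w_i^{0.56})$ ports in all. Arrange them in $O(\rho)$ rows of at most $\rho=\ceil{w_i^{0.28}}$ ports. Give each row \emph{switches} numbered $1,\ldots,2\rho$. A port is adjacent to the switches of its row, and switches of the node with equal numbers are adjacent.

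When two matched strands both have ports, we connect these ports through the switches of their rows that bear one common number. The other connections use at most $2\rho-2$ numbers in the two rows, so a free number exists and nothing has to be rerouted. Each path thus gets a sequence of ports and switches, and different paths are disjoint.

Give each port and switch of a level-$i$ node a \emph{cell}, consisting of $\ceil{w_i^{0.01}}$ unit arcs inside the node. Give the node one more such cell, its \emph{signal cell}. These cells take an $O(w_i^{-0.43})$ fraction of the node. As $w_0$ is large, we can make all cells disjoint by choosing them level by level from the leaves. They depend only on $M$. Call two cells adjacent if their ports or switches are. The cells adjacent to a level-$i$ cell have $O(w_i^{0.3})$ unit arcs in total.

\paragraph{Placing the balls.}
On each path, replace every port and switch by the first carrier in its cell, skipping it if there is none. Then shift the balls along the path. The source goes to the slot of the first carrier, the ball of that carrier goes to the next slot, and so on until the sink is filled. Every other carrier keeps its ball in its own slot.

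\subsection{Bounding the expected number of visits}
A node is \emph{bad} if an incident edge has more strands than ports, or if one of its switches or one of the ports of its incident edges has no carrier in its cell.

\begin{lemma}\label{lem:where}
A ball $x$ is stored in the leaf containing $h(x)$, in a cell adjacent to a cell containing $h(x)$, or in a bad node containing $h(x)$.
\end{lemma}
\begin{proof}
This is clear if $x$ is on no path. Otherwise consider the part of its path between $x$ and its slot. Nothing is skipped in a passage through a good node. So if this part includes a step of such a passage, it is just that step, and one of the first two cases holds. Otherwise all the nodes it goes through are bad, and the highest of them contains both of its ends.
\end{proof}

\begin{lemma}\label{lem:bad}
A given node of level $i$ is bad, or has no slot in its signal cell, with probability $O(\exp(-w_i^{\Omega(1)}))$. This remains true if the position of one ball is fixed.
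\end{lemma}
\begin{proof}
A unit arc has $\Theta(1)$ balls and slots in expectation. In a cell of $k$ unit arcs, a standard occupancy bound shows that $\Omega(k)$ of them have a ball in their first half, except with probability $e^{-\Omega(k)}$. Except with probability $e^{-\Omega(k)}$, one of these also has a slot in its second half, and then it contains a carrier. By a union bound over the relevant cells and edges, it remains to bound $\Pr[|\delta(v)|>u]$ for a node $v$ of $w$ unit arcs, where $u=w^{0.55}$.

The \emph{excess} of an arc is its number of balls minus its number of slots. Let $F(p)$ be the largest excess of an arc ending at $p$, the empty arc included. This is the number of balls that the forwarding scheme sends past $p$. If $v$ runs from $p$ to $p'$, then $\delta(v)=F(p')-F(p)$. An arc of $\ell$ unit arcs has mean excess at most $-\eps\ell/4$. By Chernoff bounds, for $u\ge0$, its excess is at least $u-O(1)$ with probability
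\begin{equation}\label{eq:excess}
O\bigl(\exp(-\Omega((u+\eps\ell)^2/(u+\ell)))\bigr).
\end{equation}
The same bound holds if we leave out the slots of the first and last unit arcs, so it also covers arcs that are not aligned.

We have that $\delta(v)$ is at most the largest excess of a final segment of $v$. Summing \eqref{eq:excess} over $\ell\le w$ gives $\Pr[\delta(v)>u]=O(w)e^{-\Omega(w^{0.1})}$. For the other direction, suppose first that $\eps\le w^{-1/2}$. Then $-\delta(v)$ is at most the number of slots minus the number of balls in $v$. This has mean at most $\sqrt w+1$, so it exceeds $u$ with probability $O(e^{-\Omega(w^{0.1})})$. If $\eps>w^{-1/2}$, we use $-\delta(v)\le F(p)$. The exponent in \eqref{eq:excess} is then $-\Omega(w^{0.05}+\ell/w)$, and the sum over all $\ell$ is $O(w)e^{-\Omega(w^{0.05})}$. Fixing one ball changes each count by at most one.
\end{proof}

The search first visits the candidates in the cells adjacent to the cell containing $h(x)$, if there is such a cell. The expected cost is $\sum_iO(w_i^{-0.43}w_i^{0.3})=O(1)$. It then visits the candidates in the nodes containing $h(x)$, level by level from the leaf.

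Set the stop bit of a slot in the signal cell of $v$ if no proper ancestor of $v$ is bad. The search may end after $v$ if it has seen such a bit. By Lemma~\ref{lem:where}, a present ball has been found by then, whether or not the bits are stored. By Lemma~\ref{lem:bad}, the search goes beyond level $i$ with probability $O(\exp(-w_i^{\Omega(1)}))$. The number of candidates in the next node has second moment $O(w_{i+1}^2)$. By Cauchy--Schwarz, the expected cost of all levels is
\[O(w_0)+\sum_iO(w_{i+1})\exp(-w_i^{\Omega(1)})=O(1).\]

\subsection{Bounding the expected number of moves}
A ball update inserts or deletes $O(1)$ letters. A bin update inserts or deletes $O(m/n)$ slots in expectation, and which slots these are is independent of their positions. We make these edits one at a time, inserting slots first and deleting them last. There are then always at least $1+\eps$ slots per ball.

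Consider an edit at position $p$. Of the two configurations, take the one with fewer balls or more slots, and let $t$ be its first inactive slot at or after $p$. The edit changes $O(1)$ carriers, sources and sinks in the unit arc of $p$. Elsewhere it can only change whether $t$ is active. Hence $\delta$ changes by at most one, and only along the tree path between the leaves of $p$ and $t$.

At each node of this path, $O(1)$ strands, sources or sinks appear or disappear. We rematch them and their former partners, and route the new connections, leaving all others alone. This changes $O(1)$ steps of the paths per node. Each changed step or carrier moves $O(1)$ balls. The edit therefore moves $O(1+I)$ balls, where $I$ is the lowest level at which one node contains both $p$ and $t$.

Let $\Lambda$ be $M$ times the clockwise distance from $p$ to $t$. The open arc from the last inactive slot before $p$ to $t$ has nonnegative excess. There are $O(\ell)$ aligned arcs of $\ell$ unit arcs around $p$, so \eqref{eq:excess} with $u=0$ gives
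\[\E[\Lambda]=O\Bigl(\sum_{\ell\ge1}\ell^2e^{-\Omega(\eps^2\ell)}\Bigr)=O(\eps^{-6}).\]
The positions are invariant under rotation, so $p$ is uniform given $\Lambda$. Hence $\Pr[I>i]\le\E[\Lambda]/w_i$. Below the root we have $w_i\ge2^{1.01^i}$, and so
\[\E[I]\le\sum_i\min\{1,O(\eps^{-6})2^{-1.01^i}\}=O(\log\log(1/\eps)).\]
This completes the proof of Theorem~\ref{thm:fixed}. \qed

\end{document}
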